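\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem{defn}{Definition}

\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Dv}{\mathfrak{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\br}{br}

\begin{document}

\title{Breaks of periodicity in the continued fractions of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the product of the first $N$ partial quotients of a real algebraic number of degree at least three is at least $\exp(c(\log N/\log\log N)^2)$. More generally, we bound from below the number of partial quotients which break a given period. This gives the transcendence of Maillet--Baker continued fractions with one repeated block whose repetition numbers grow only like $\exp(k^{1/2+\varepsilon})$. We also show that one of any two consecutive Fibonacci numbers $F_n,F_{n+1}$ has at least $c(\log n)^2/\log\log n$ nonzero digits in a given base. The proofs are effective. They combine Mahler's auxiliary function with Roth's theorem over function fields.
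\end{abstract}

\section{Introduction and the results}\label{sec:1}
Let $\xi=[a_0;a_1,a_2,\ldots]$ be a real algebraic number of degree at least three. Its partial quotients are expected to behave like those of almost all real numbers (cf.\ Khinchin \cite{Kh}), so that, for instance, $a_1\cdots a_N$ should grow exponentially. The known results are much weaker. The oldest of them, which go back to Maillet \cite{Mai}, say that the expansion of $\xi$ cannot remain periodic for too long.

By a word we mean a finite sequence of positive integers, and we write $\omega^\lambda$ for the word $\omega$ repeated $\lambda$ times. Consider a sequence, not ultimately periodic, of the form
\begin{equation}\label{eq:quasi}
a_1a_2a_3\ldots=\omega_1^{\lambda_1}\omega_2^{\lambda_2}\omega_3^{\lambda_3}\ldots,
\end{equation}
where the $\lambda_k$ are positive integers and the $\omega_k$ belong to a finite set of nonempty words. Baker deduced the following from Roth's theorem over number fields.

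\begin{thm}[Baker \cite{Baker}]\label{thm:Baker}
If $\liminf_{k\to\infty}\lambda_{k+1}/\lambda_k>2$ in \eqref{eq:quasi}, then $[0;a_1,a_2,\ldots]$ is transcendental.
\end{thm}

The Subspace Theorem made it possible to replace $2$ by $1$, and to prove more.

\begin{thm}[Adamczewski and Bugeaud \cite{AB}]\label{thm:AB}
Let $n_k$ be the length of $\omega_1^{\lambda_1}\ldots\omega_{k-1}^{\lambda_{k-1}}$ in \eqref{eq:quasi}. If $\limsup_{k\to\infty}\lambda_k/n_k>0$, then $[0;a_1,a_2,\ldots]$ is transcendental.
\end{thm}

These theorems, like the more general criteria of Bugeaud \cite{Bug}, need patterns whose length is proportional to their position. Shorter patterns have been treated with the Quantitative Subspace Theorem. In this way Bugeaud and Evertse \cite{BE} showed that an irrational algebraic number has $\gg(\log N)^{3/2}(\log\log N)^{-1/2}$ digit changes among its first $N$ digits in an integer base. Stephan \cite{Ste} recently showed that the continued fraction of $\xi$ has more than $n(\log n)^{1/2-\varepsilon}$ distinct blocks of length $n$ for infinitely many $n$. The exponents $3/2$ and $1/2$ both come from the number of variables needed in Roth's method, and \cite{Ste} explains why the second is the limit of that method. For the nonzero binary digits of an algebraic number there is a bound by a power of $N$, due to Bailey, Borwein, Crandall, and Pomerance \cite{BBCP}, but we know of no counterpart of their argument for continued fractions.

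Our purpose is to reach the exponent $2$ for the number of breaks of a period in a continued fraction. Fix a nonempty word $\omega$. For a word $W$, let $\br_\omega(W)$ be the least $v\geq0$ such that
\begin{equation}\label{eq:W}
W=\omega^{k_0}x_1\omega^{k_1}x_2\ldots x_v\omega^{k_v}
\end{equation}
with single letters $x_1,\ldots,x_v$ and integers $k_0,\ldots,k_v\geq0$. If $\omega$ is the one-letter word $1$, then $\br_\omega(W)$ counts the letters of $W$ different from $1$. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $\xi=[a_0;a_1,a_2,\ldots]$ be a real algebraic number of degree at least three, $\omega$ a nonempty word, and $0<\theta<1$. There are effectively computable positive constants $c$ and $N_0$, depending only on $\xi$, $\omega$, and $\theta$, such that
$$
\br_\omega(a_1a_2\ldots a_N)\geq c\left(\frac{\log N}{\log\log N}\right)^2
$$
for every $N\geq N_0$ with $\max_{1\leq i\leq N}a_i\leq\exp(N^\theta)$.
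\end{thm}

The first consequence needs no assumption on the size of the partial quotients.

\begin{cor}\label{cor:product}
Let $\xi=[a_0;a_1,a_2,\ldots]$ be a real algebraic number of degree at least three. There are effectively computable positive constants $c$ and $N_0$ such that
$$
\prod_{i=1}^Na_i\geq\exp\left(c\left(\frac{\log N}{\log\log N}\right)^2\right)\quad(N\geq N_0).
$$
\end{cor}

The second allows subexponential repetition numbers in the problem of Maillet and Baker, provided that it is always the same block which is repeated.

\begin{cor}\label{cor:MB}
Let $\omega$ be a nonempty word, let $W_1,W_2,\ldots$ belong to a finite set of words, and let $\lambda_1,\lambda_2,\ldots$ be positive integers with
$$
\limsup_{k\to\infty}\frac{\log\lambda_k}{\sqrt{k}\,\log k}=\infty.
$$
If $a_1a_2a_3\ldots=\omega^{\lambda_1}W_1\omega^{\lambda_2}W_2\ldots$ is not ultimately periodic, then $[0;a_1,a_2,\ldots]$ is transcendental.
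\end{cor}

\begin{ex}
Let $\eta>1/2$ and $\lambda_k=\lfloor\exp(k^\eta)\rfloor$. By Corollary \ref{cor:MB} the number
$$
[0;\underbrace{1,\ldots,1}_{\lambda_1},2,\underbrace{1,\ldots,1}_{\lambda_2},2,\underbrace{1,\ldots,1}_{\lambda_3},2,\ldots]
$$
is transcendental. For $\eta<1$ it is not covered by Theorem \ref{thm:AB}, since then $\lambda_k=o(\lambda_1+\cdots+\lambda_{k-1})$.
\end{ex}

The same method applies to the digits of rational approximations to algebraic numbers. Let $b\geq2$ be an integer and let $s_b(x)$ be the number of nonzero digits of a positive integer $x$ in base $b$. Bugeaud and Nguyen \cite{BN} proved, by the Subspace Theorem, that $s_b$ tends to infinity along the denominators of the convergents to an irrational algebraic number. For linear recurrences, linear forms in logarithms give an explicit rate. We quote the case of the Fibonacci numbers $F_n$.

\begin{thm}[Stewart \cite{Stewart}]\label{thm:Stewart}
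For all large $n$ we have $s_b(F_n)\gg\log n/\log\log n$.
\end{thm}

We gain a factor $\log n$ when the numerator and the denominator are counted together.

\begin{thm}\label{thm:digits}
Let $\xi$ be a real irrational algebraic number, $b\geq2$ an integer, and $\delta>0$. There are effectively computable positive constants $c$ and $Y_0$, depending only on $\xi$, $b$, and $\delta$, such that
$$
s_b(x)+s_b(y)\geq c\,\frac{(\log\log y)^2}{\log\log\log y}
$$
for all positive integers $x,y$ with $y\geq Y_0$ and $|\xi-x/y|\leq y^{-\delta}$.
\end{thm}

This applies to all convergents to a positive irrational algebraic number, and to the solutions of a Pell equation. For $\xi=(1+\sqrt5)/2$ it reads as follows.

\begin{cor}\label{cor:Fib}
For all large $n$ we have
$$\max\{s_b(F_n),s_b(F_{n+1})\}\gg\frac{(\log n)^2}{\log\log n},$$
with effectively computable constants depending only on $b$.
\end{cor}

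\begin{rem}
The expected orders of magnitude in Theorem \ref{thm:main} and Corollary \ref{cor:Fib} are $N$ and $n$, and we remain far from them. Corollary \ref{cor:Fib} does not improve Theorem \ref{thm:Stewart} for an individual $F_n$. Our proof of Corollary \ref{cor:MB} does not extend to sequences \eqref{eq:quasi} in which unrelated blocks are repeated many times.
\end{rem}

Theorems \ref{thm:main} and \ref{thm:digits} follow from two statements about short ranges of indices.

\begin{thm}\label{thm:local}
Let $\xi$, $\omega$, and $\theta$ be as in Theorem \ref{thm:main}. There are effectively computable positive constants $\kappa_0$ and $n_0$ with the following property. Let $n\geq n_0$ and $n'=\lceil n(\log n)^{\kappa_0}\rceil$. If $\prod_{i=1}^na_i\leq n^n$ and $a_i\leq\exp(n^\theta)$ for $n<i\leq n'$, then
$$
\br_\omega(a_{n+1}\ldots a_{n'})>\frac{1-\theta}{4}\cdot\frac{\log n}{\log\log n}.
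$$
\end{thm}

\begin{thm}\label{thm:local2}
Let $\xi$ and $b$ be as in Theorem \ref{thm:digits}. There are effectively computable positive constants $c_0$, $\kappa_0$, and $n_0$ with the following property. Let $n\geq n_0$ and $n'=\lceil n(\log n)^{\kappa_0}\rceil$. Let $x_k,y_k\in\{0,\ldots,b-1\}$ $(k\geq0)$ satisfy $(x_0,y_0)\neq(0,0)$ and
$$
\Bigl|\sum_{k=0}^\infty(x_k-\xi y_k)b^{-k}\Bigr|\leq b^{-n'}.
$$
Then $(x_k,y_k)\neq(0,0)$ for more than $c_0\log n$ indices $k$ with $n<k\leq n'$.
\end{thm}

The idea of the proofs is this. If there are few breaks, then by Dirichlet's theorem the distances between them are all close to multiples of one large number $q$. This device is known as rectification in additive number theory (cf.\ \cite{BLR}). An algebraic number of moderate height is then very close to the value of a rational function with small coefficients at the $q$-th power of a fixed number. The auxiliary function of Mahler's method \cite{Mahler,N} shows that this rational function is very close to an algebraic function of moderate height. No functional equation is needed for this step; values of power series without functional equations were treated earlier, by the Subspace Theorem, by Corvaja and Zannier \cite{CZ}. Finally, a long periodic stretch contradicts Roth's theorem over function fields.

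Section \ref{sec:2} derives Theorems \ref{thm:main} and \ref{thm:digits} and the corollaries from Theorems \ref{thm:local} and \ref{thm:local2}. Section \ref{sec:3} contains a general criterion, Theorem \ref{thm:criterion}. In Section \ref{sec:4} we apply it to prove Theorems \ref{thm:local} and \ref{thm:local2}. All constants in this paper are effectively computable.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:digits}}\label{sec:2}
Here we take Theorems \ref{thm:local} and \ref{thm:local2} for granted. Given $0<\tau<1$, $\kappa_0>0$, and a large integer $N$, define
\begin{equation}\label{eq:windows}
n_1:=\lceil N^\tau\rceil,\qquad n_{j+1}:=\lceil n_j(\log n_j)^{\kappa_0}\rceil\quad(j\geq1),
\end{equation}
and let $J$ be the largest integer with $n_{J+1}\leq N$. Since $n_{j+1}\leq2n_j(\log N)^{\kappa_0}$ for $j\leq J+1$, we have
\begin{equation}\label{eq:J}
J\gg\log N/\log\log N.
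\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\br_\omega(a_1\ldots a_N)\leq(\log N)^2$. Put $\tau:=(1+\theta)/2$, let $\kappa_0$ be given by Theorem \ref{thm:local} with $\theta/\tau$ in place of $\theta$, and use \eqref{eq:windows}. For $N^\tau\leq n\leq N$ and $N$ large we have
$$
\sum_{i=1}^n\log a_i\leq O(n)+N^\theta(\log N)^2\leq n\log n,
$$
and $a_i\leq\exp(n^{\theta/\tau})$ for $1\leq i\leq N$. Hence Theorem \ref{thm:local} gives
$$\br_\omega(a_{n_j+1}\ldots a_{n_{j+1}})\gg\log N/\log\log N\quad(1\leq j\leq J).$$
Let $r$ be the length of $\omega$. Cutting a decomposition \eqref{eq:W} at one place destroys at most one copy of $\omega$. Therefore
$$
\br_\omega(a_1\ldots a_N)\geq\sum_{j=1}^J\br_\omega(a_{n_j+1}\ldots a_{n_{j+1}})-(J+1)r,
$$
and the theorem follows from \eqref{eq:J}.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:product} and \ref{cor:MB}]
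Corollary \ref{cor:product} is clear if one of $a_1,\ldots,a_N$ exceeds $\exp(\sqrt N)$. Otherwise it follows from Theorem \ref{thm:main} with $\omega=1$ and $\theta=1/2$.

The number in Corollary \ref{cor:MB} is neither rational nor quadratic. Suppose that it is algebraic, and let $N\geq\lambda_k$ be the length of $\omega^{\lambda_1}W_1\ldots W_{k-1}\omega^{\lambda_k}$. For large $k$, Theorem \ref{thm:main} gives $(\log N/\log\log N)^2\ll k$. Hence $\log\lambda_k\leq\log N\ll\sqrt k\log k$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]
Let $b^l\leq\max\{x,y\}<b^{l+1}$, and write the finite expansions $xb^{-l}=\sum_{k\geq0}x_kb^{-k}$ and $yb^{-l}=\sum_{k\geq0}y_kb^{-k}$. Then $(x_0,y_0)\neq(0,0)$ and
$$
\Bigl|\sum_{k\geq0}(x_k-\xi y_k)b^{-k}\Bigr|=yb^{-l}\,|x/y-\xi|\leq b^{-N},\qquad N:=\left\lfloor\frac{\delta\log y}{\log b}\right\rfloor-1.
$$
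Use \eqref{eq:windows} with $\tau=1/2$ and the constant $\kappa_0$ of Theorem \ref{thm:local2}. That theorem applies to $n=n_1,\ldots,n_J$, so that $s_b(x)+s_b(y)\gg J\log N$. By \eqref{eq:J} this is the assertion.
\end{proof}

\section{Polynomials of small size}\label{sec:3}
Throughout this section, $K\subset\C$ is a number field of degree $D$ and $\alpha\in K$ satisfies $0<|\alpha|<1$. We put $\rho:=\log(1/|\alpha|)$. We write $h$ for the absolute logarithmic Weil height, and recall Liouville's inequality
\begin{equation}\label{eq:Liouville}
\log|\gamma|\geq-Dh(\gamma)\quad(\gamma\in K^\times)
\end{equation}
(cf.\ \cite[Section 1.5]{BG}). For Puiseux series over $\Qbar$ in $z$ and in $1/z$, we write $\ord_0$ and $\ord_\infty$ for the respective orders, normalized by $\ord_0z=1$ and $\ord_\infty z=-1$.

\subsection{The size of a polynomial}
For a matrix $M$ over $K$, let $\|M\|$ be the sum, over the entries of $M$, of the largest absolute value of a conjugate of the entry. Elements of $K$ are regarded as $1\times1$ matrices. Fix a real number $q\geq1$.

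\begin{defn}
Let $f$ be a matrix over $K[z]$, and write
$$
f(z)=\sum_{m\geq0}f_m\,\alpha^{\lfloor qm\rfloor}z^m
$$
with matrices $f_m$ over $K$. For $w\geq1$, we say that $f$ has \emph{$q$-size at most $w$} if $\sum_m\|f_m\|\leq e^w$ and if the entries of all the $f_m$ become algebraic integers after multiplication by one positive integer not exceeding $e^w$.
\end{defn}

If $w$ is much smaller than $q$, then $f(1)$ is a number with small digits in a large base, and no carries occur. Kayal and Saha \cite{KS} used the same observation to transfer estimates from power series to integers.

\begin{lem}\label{lem:size}
There is $c_1\geq1$, depending only on $K$ and $\alpha$, such that the following holds whenever $f$ and $g$ have $q$-size at most $w$ and $w'$, respectively.
\begin{enumerate}
\item The matrices $f\pm g$ and $fg$, when defined, have $q$-size at most $w+w'+c_1$.
\item If $f\in K[z]$ has degree at most $d$, then $|f(1)|\leq e^w$ and $h(f(1))\leq c_1(qd+w)$.
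\item If $0\neq f\in K[z]$ and $q\geq c_1w$, then
$$e^{-q}|\alpha|^{q\ord_0f}\leq|f(1)|\leq e^{q}|\alpha|^{q\ord_0f}.$$
If moreover $|f(1)|\geq e^{-w}$, then $f(0)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) holds because $\lfloor qm\rfloor+\lfloor qm'\rfloor-\lfloor q(m+m')\rfloor$ is $0$ or $-1$. For (ii), the number $f(1)$ is a polynomial in $\alpha$ of degree at most $qd$ with coefficients $f_m$. Estimating it at every place gives $h(f(1))\leq qd\,h(\alpha)+2w$.

For (iii), let $o:=\ord_0f$. We have $h(f_o)\leq2w$, so that $|f_o|\geq e^{-2Dw}$ by \eqref{eq:Liouville}. On the other hand,
$$
\Bigl|\sum_{m>o}f_m\alpha^{\lfloor qm\rfloor}\Bigr|\leq e^w|\alpha|^{\lfloor qo\rfloor+q-1}\leq\tfrac12e^{-2Dw}|\alpha|^{\lfloor qo\rfloor}
$$
if $c_1$ is large. Thus $|f(1)|\,|\alpha|^{-\lfloor qo\rfloor}$ lies between $\frac12e^{-2Dw}$ and $e^w$, which gives both inequalities for large $c_1$. Finally, $f(0)=0$ implies $|f(1)|\leq e^w|\alpha|^{q-1}<e^{-w}$.
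\end{proof}

\subsection{Criterion for the precision of an approximation}
In the next theorem, $A(1)/B(1)$ approximates a number $\gamma$ of height at most $H$ with precision $R$, and $U/V$ plays the role of a truncation of $A/B$ just before a long gap. For an automorphism $\sigma$ of $\Qbar$, we write $f^\sigma$ for the result of applying $\sigma$ to the coefficients of $f$.

\begin{thm}\label{thm:criterion}
There is $\kappa\geq2$, depending only on $K$ and $\alpha$, with the following property. Let $w,q,H,R,t$ be positive real numbers with
\begin{equation}\label{eq:parameters}
w\geq\max\{1,\log H\},\qquad\kappa w\leq q\leq H,\qquad t\geq2.
\end{equation}
Let $\gamma\in K$ satisfy $h(\gamma)\leq H$, let $A,B,U,V\in K[z]$ have $q$-size at most $w$, and let $d\geq0$ be an integer. Assume the following four conditions.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\Roman{enumi})}
\item $|B(1)|\geq e^{-w}$ and $|A(1)-\gamma B(1)|\leq e^w|\alpha|^R$.
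\item $|V(1)|\geq e^{-w}$ and $U(1)\neq\gamma V(1)$.
\item $\max\{\deg U,\deg V\}\leq d\leq R/(\kappa q)$ and $\ord_0(AV-BU)\geq d+R/(\kappa tq)$.
\item Either $U=1$, or there is an automorphism $\sigma$ of $\Qbar$ such that $U^\dagger(z):=z^dU^\sigma(1/z)$ and $V^\dagger(z):=z^dV^\sigma(1/z)$ satisfy $\ord_0(UV^\dagger-VU^\dagger)\geq d$.
\end{enumerate}
Then $R\leq t^\kappa H$.
\end{thm}

The proof rests on two propositions. We say that a Puiseux series is \emph{of type $(T,L)$} if it is a root of a nonzero polynomial in $\Qbar[z,X]$ of degree at most $T$ in $z$ and at most $L$ in $X$. The first proposition passes from numbers to functions.

\begin{prop}\label{prop:Mahler}
There is an integer $L\geq1$, depending only on $K$ and $\alpha$, such that the following holds if $\kappa$ is large enough in terms of $K$ and $\alpha$. Let $w,q,H,R,\gamma,A,B$ be as in Theorem \ref{thm:criterion}, and assume {\rm(I)} and $R\geq\kappa H$. Then there is a Puiseux series $\Gamma$ in $z$ of type $(2LH/q,L)$ such that
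$$\ord_0(A-\Gamma B)\geq\frac{R}{2Lq}.$$
\end{prop}

The second is a case of Roth's theorem over function fields, at two places. Effective forms of that theorem are due to Osgood \cite{Osgood} and Wang \cite{Wang}. We need the error term to be polynomial in $1/\varepsilon$, so we include a proof, which follows the Wronskian argument of Steinmetz \cite{Steinmetz}.

\begin{prop}\label{prop:Roth}
For every $L\geq1$ there is $\kappa_1=\kappa_1(L)>0$ with the following property. Let $T\geq1$, and let $\Gamma_0$ and $\Gamma_\infty$ be Puiseux series of type $(T,L)$ in $z$ and in $1/z$, respectively. Let $U,V\in\Qbar[z]$ have degree at most $d$ and satisfy
$$V(0)\neq0,\qquad U\neq\Gamma_0V,\qquad\ord_\infty(U-\Gamma_\infty V)\geq0.$$
Then, for every $\varepsilon$ with $0<\varepsilon\leq1/2$,
$$\ord_0(U-\Gamma_0V)\leq(1+\varepsilon)d+\varepsilon^{-\kappa_1}T.$$
\end{prop}

\subsection{Proof of Theorem \ref{thm:criterion}}
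\begin{proof}[Proof of Proposition \ref{prop:Mahler}]
Fix an integer $S$ with
\begin{equation}\label{eq:S}
\rho S>3+D(h(\alpha)+2),
\end{equation}
and put $L:=2DS$ and $T:=\lceil LH/q\rceil$. Since $q\leq H$, we have $LH\leq qT\leq2LH$. In this proof the implied constants depend only on $K$ and $\alpha$. By \eqref{eq:parameters}, any given quantity $O(w)$ is at most $q/c_1$ once $\kappa$ is large.

We look for integers $p_{jm}$, not all zero, such that the polynomials
$$
P_j(z):=\sum_{m=0}^{T-1}p_{jm}\alpha^{\lfloor qm\rfloor}z^m\quad(0\leq j\leq L),\qquad E:=\sum_{j=0}^LP_jA^jB^{L-j}
$$
satisfy $\ord_0E\geq ST$. Write $E=\sum_kE_k\alpha^{\lfloor qk\rfloor}z^k$. Each $E_k$ is a linear form in the $p_{jm}$. Its coefficients have conjugates of absolute value at most $e^{O(w)}$. They have the common denominator $(d_Ad_Bd_\alpha)^L\leq e^{O(w)}$, where $d_A,d_B$ are the integers in the definition of the sizes of $A,B$, and $d_\alpha$ is a denominator of $1/\alpha$. In terms of an integral basis of $K$, the conditions $E_k=0$ $(k<ST)$ become $DST$ linear equations with integer coefficients bounded by $e^{O(w)}$. There are $(L+1)T>2DST$ unknowns, and $T\leq2LH\leq2Le^w$. By Siegel's lemma \cite[Section 2.9]{BG} there is a nonzero solution with
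$$\sum_{j,m}|p_{jm}|\leq e^{O(w)}.$$
Then $E$ has $q$-size $O(w)$, and Lemma \ref{lem:size} (iii) gives
\begin{equation}\label{eq:E1}
|E(1)|\leq e^q|\alpha|^{qST}.
\end{equation}

Put $\Delta:=\sum_{j=0}^LP_j(1)\gamma^j$. By Lemma \ref{lem:size} (ii) and (I), the numbers $A(1)$, $B(1)$, and $\gamma B(1)$ have absolute value at most $2e^w$. Hence, again by (I),
\begin{equation}\label{eq:E2}
|E(1)-B(1)^L\Delta|=\Bigl|\sum_{j=0}^LP_j(1)B(1)^{L-j}\bigl(A(1)^j-(\gamma B(1))^j\bigr)\Bigr|\leq e^q|\alpha|^R.
\end{equation}
If $\kappa\geq2LS$, then $R\geq qST$. Since $|B(1)|^{-L}\leq e^q$, the inequalities \eqref{eq:E1} and \eqref{eq:E2} give
$$\log|\Delta|\leq3q-\rho SqT.$$
On the other hand, $\Delta$ is a polynomial with coefficients $p_{jm}$, of degree at most $qT$ in $\alpha$ and at most $L$ in $\gamma$. Thus
$$h(\Delta)\leq qT\,h(\alpha)+LH+q\leq(h(\alpha)+2)qT.$$
By \eqref{eq:Liouville} and \eqref{eq:S}, these two estimates force $\Delta=0$.

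Now \eqref{eq:E2} says that $|E(1)|\leq e^q|\alpha|^R$. By the lower bound in Lemma \ref{lem:size} (iii),
$$\ord_0E\geq R/q-2/\rho,$$
and this also holds if $E=0$. Factor the nonzero polynomial $\sum_jP_jX^j$ as $P_l\prod_{i=1}^l(X-\Gamma_i)$, where $0\leq l\leq L$ and the $\Gamma_i$ are Puiseux series in $z$. Since $B(0)\neq0$ by Lemma \ref{lem:size} (iii), we obtain
$$
\sum_{i=1}^l\ord_0(A-\Gamma_iB)=\ord_0E-\ord_0P_l\geq\frac Rq-\frac2\rho-\frac{2LH}{q}\geq\frac{R}{2q}
$$
for large $\kappa$. Therefore $l\geq1$, and one of the $\Gamma_i$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Roth}]
Here the implied constants depend only on $L$. Let $P\in\Qbar[z,X]$ be the product of the two polynomials satisfied by $\Gamma_0$ and $\Gamma_\infty$. Let $F$ be the splitting field of $P$ over $\Qbar(z)$, of degree $\nu\leq(2L)!$, and let $y_1,\ldots,y_r\in F$ $(r\leq2L)$ be the distinct roots. Each $y_i$ has at most $2\nu T$ poles, counted with multiplicity. So the sum $\Dv=\sum_\p\Dv_\p\,\p$ of their pole divisors has degree $O(T)$. The extension $F/\Qbar(z)$ is ramified only above $\infty$ and above the zeros of the leading coefficient and of the discriminant of the squarefree part of $P$. By the Riemann--Hurwitz formula, the genus $g$ of $F$ is $O(T)$.

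Let $\Sigma_0$ and $\Sigma_\infty$ be the sets of places of $F$ above $0$ and $\infty$, and put $\mu:=\ord_0(U-\Gamma_0V)$. Each of these places comes from an embedding of $F$ in the corresponding field of Puiseux series, and the image contains all the roots of $P$. Hence for each such $\p$ there is $y_\p\in\{y_1,\ldots,y_r\}$ with
\begin{equation}\label{eq:places}
\ord_\p(U-y_\p V)=\mu\ord_\p z\quad(\p\in\Sigma_0),\qquad\ord_\p(U-y_\p V)\geq0\quad(\p\in\Sigma_\infty).
\end{equation}

Let $\La_s$ be the $\Qbar$-span of the monomials of degree at most $s$ in $y_1,\ldots,y_r$, and let $l_s$ be its dimension. Every $f\in\La_s$ satisfies $\ord_\p f\geq-s\Dv_\p$ for all $\p$. Since $1\leq l_s\leq(s+1)^{2L}$, there is $s=O(\varepsilon^{-2})$ with $l_{s+1}\leq(1+\varepsilon)l_s$. We fix such an $s$.

Suppose first that $Uf+Vf'=0$ for some $f\in\La_s$ and $f'\in\La_{s+1}$, not both zero. Then $f\neq0$. For $\p\in\Sigma_0$ we have $f(U-y_\p V)=-V(f'+y_\p f)\neq0$ and $\ord_\p V=0$, so that
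$$\mu\ord_\p z=\ord_\p(f'+y_\p f)-\ord_\p f\leq(2s+1)\deg\Dv.$$
This gives $\mu\leq O(\varepsilon^{-2}T)$, which suffices.

Otherwise the space $\mathcal{W}:=U\La_s+V\La_{s+1}$ has dimension $u:=l_s+l_{s+1}$. For each place $\p$, the function $\ord_\p$ takes exactly $u$ values on $\mathcal{W}\setminus\{0\}$. Let $j(\p)$ be their sum. It is at least the sum of the orders of the elements of any basis of $\mathcal{W}$. The Wronskian of a basis with respect to $z$, multiplied by $(dz)^{\binom u2}$, is a nonzero differential of weight $\binom u2$ whose order at $\p$ is $j(\p)-\binom u2$. Therefore
\begin{equation}\label{eq:Plucker}
\sum_\p\left(j(\p)-\binom u2\right)=\binom u2(2g-2).
\end{equation}
If $\p\notin\Sigma_0\cup\Sigma_\infty$, then the $u$ values are distinct integers not less than $-(s+1)\Dv_\p$, and so
$$j(\p)-\binom u2\geq-u(s+1)\Dv_\p.$$
If $\p\in\Sigma_0\cup\Sigma_\infty$, then $\mathcal{W}=(U-y_\p V)\La_s\oplus V\La_{s+1}$, because $y_\p\La_s\subset\La_{s+1}$. Hence, by \eqref{eq:places},
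$$
j(\p)\geq-u(s+1)\Dv_\p+\begin{cases}l_s\,\mu\ord_\p z&(\p\in\Sigma_0),\\ l_{s+1}\,d\ord_\p z&(\p\in\Sigma_\infty).\end{cases}
$$
The numbers $\ord_\p z$ add up to $\nu$ over $\Sigma_0$ and to $-\nu$ over $\Sigma_\infty$, and these two sets have at most $2\nu$ elements together. Thus \eqref{eq:Plucker} yields
$$
\nu(l_s\mu-l_{s+1}d)\leq u(s+1)\deg\Dv+\binom u2(2g-2+2\nu).
$$
The right-hand side is at most $\varepsilon^{-\kappa_1}T$ for a suitable $\kappa_1=\kappa_1(L)$. Dividing by $\nu l_s$, we obtain the proposition.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:criterion}]
Let $L$ and $\kappa_1$ be as in the propositions, and take $\kappa\geq4L$ large. Since $t^\kappa\geq\kappa$, we may assume that $R\geq\kappa H$. Let $\Gamma$ be given by Proposition \ref{prop:Mahler}. By Lemma \ref{lem:size} (iii) we have $B(0)V(0)\neq0$. Put $G:=AV-BU$, a polynomial of $q$-size $O(w)$. Then
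\begin{equation}\label{eq:identity}
B(U-\Gamma V)=V(A-\Gamma B)-G.
\end{equation}
By (III) we have $d+R/(\kappa tq)\leq2R/(\kappa q)\leq R/(2Lq)$. Hence \eqref{eq:identity} and (III) give
\begin{equation}\label{eq:lower}
\ord_0(U-\Gamma V)\geq d+\frac{R}{\kappa tq}.
\end{equation}

We claim that $U\neq\Gamma V$. Otherwise $\ord_0G\geq R/(2Lq)$ by \eqref{eq:identity}, so that $|G(1)|\leq e^q|\alpha|^{R/(2L)}$ by Lemma \ref{lem:size} (iii). The number $\zeta:=\gamma V(1)-U(1)$ is nonzero by (II), and
$$B(1)\zeta=G(1)-V(1)(A(1)-\gamma B(1)).$$
By (I) and $q\leq H\leq R/\kappa$, it follows that
$$\log|\zeta|\leq3q-\frac{\rho R}{2L}\leq\left(\frac3\kappa-\frac{\rho}{2L}\right)R.$$
By Lemma \ref{lem:size} (ii) and (III), we also have
$$h(\zeta)\leq H+2c_1(qd+w)+\log2\leq(2c_1+4)R/\kappa.$$
For large $\kappa$ this contradicts \eqref{eq:Liouville}, and the claim is proved.

Next we find a series $\Gamma_\infty$ in $1/z$ of type $(2LH/q,L)$ with $\ord_\infty(U-\Gamma_\infty V)\geq0$. If $U=1$, we take $\Gamma_\infty=0$. In the other case of (IV), the identity
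$$V(U^\dagger-\Gamma V^\dagger)=V^\dagger(U-\Gamma V)-(UV^\dagger-VU^\dagger)$$
and \eqref{eq:lower} show that $\ord_0(U^\dagger-\Gamma V^\dagger)\geq d$. Apply $\sigma^{-1}$ and replace $z$ by $1/z$. This gives $\ord_\infty(z^{-d}(U-\Gamma_\infty V))\geq d$ with $\Gamma_\infty(z):=\Gamma^{\sigma^{-1}}(1/z)$, as required.

We now apply Proposition \ref{prop:Roth} with $\Gamma_0=\Gamma$, $T=2LH/q$, and $\varepsilon=1/(2t)$. Together with \eqref{eq:lower} and $d\leq R/(\kappa q)$, it gives
$$\frac{R}{\kappa tq}\leq\frac{R}{2\kappa tq}+(2t)^{\kappa_1}\frac{2LH}{q}.$$
Hence $R\leq4L\kappa t(2t)^{\kappa_1}H$. If $\kappa$ is large, this is at most $t^\kappa H$ for all $t\geq2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:local} and \ref{thm:local2}}\label{sec:4}
The number $q$ of Theorem \ref{thm:criterion} is supplied by the following lemma.

\begin{lem}\label{lem:Dirichlet}
Let $k_1,\ldots,k_l\geq0$ and $Z\geq3$ be integers, and let $H>0$. There are a real number $q$ with $HZ^{-l}\leq q\leq H$ and integers $m_1,\ldots,m_l\geq0$ such that $|k_j-qm_j|\leq q/Z$ for $1\leq j\leq l$.
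\end{lem}

\begin{proof}
By Dirichlet's theorem on simultaneous approximation, there are integers $u$ and $m_j$ with $1\leq u\leq Z^l$ and $|uk_j/H-m_j|\leq1/Z$ for all $j$. Take $q=H/u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The implied constants depend only on $\xi$, $\omega$, and $\theta$, and $n$ is assumed to be large. For a word $W=b_1\ldots b_l$, put
$$
M(W):=\begin{pmatrix}b_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}b_l&1\\1&0\end{pmatrix}.
$$
The matrix $M(\omega)$ has a quadratic irrational eigenvalue $\beta>1$, whose conjugate $\beta'=\pm1/\beta$ is the other eigenvalue. An eigenvector for $\beta$ is $\mathbf{e}:={}^t(\eta,1)$, where $\eta>1$ has the purely periodic expansion $\omega\omega\omega\ldots$. Let $\Pi$ and $\Pi'$ be the projections onto the two eigenspaces, and put
$$K:=\Q(\xi,\beta),\qquad\alpha:=\beta'/\beta.$$
Then $|\alpha|=\beta^{-2}$ and $M(\omega)^k=\beta^k(\Pi+\alpha^k\Pi')$. Let $\kappa$ be the constant of Theorem \ref{thm:criterion}, and put $\kappa_0:=\kappa+3$.

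Suppose that the conclusion fails. Then $W:=a_{n+1}\ldots a_{n'}$ has a decomposition \eqref{eq:W} with
$$v\leq\frac{1-\theta}4\cdot\frac{\log n}{\log\log n}.$$
Put
$$
\gamma:=[a_{n+1};a_{n+2},\ldots],\qquad H:=n(\log n)^2,\qquad R:=k_0+\cdots+k_v.
$$
Then
\begin{equation}\label{eq:R}
R\gg n(\log n)^{\kappa_0}=H(\log n)^{\kappa+1}.
\end{equation}
The number $\gamma$ is the image of $\xi$ under a unimodular transformation whose entries are $O(2^nn^n)$. Hence $\gamma\in K$ has degree at least three, and $h(\gamma)\leq H$.

Apply Lemma \ref{lem:Dirichlet} to $k_0,\ldots,k_v$ with $Z:=\lceil\log n\rceil$. Since $Z^{v+1}\leq n^{(1-\theta)/2}$, we get $q$ and $m_0,\ldots,m_v$ with
$$n^{(1+\theta)/2}\leq q\leq H,\qquad\sum_{j=0}^v|k_j-qm_j|\leq\frac{(v+1)q}{Z}=o(q).$$
Consider the indices $j$ with $k_0+\cdots+k_{j-1}\leq R/(2\kappa)$. The corresponding $k_j$ add up to more than $R/(2\kappa)$. So one of these indices, say $i$, satisfies $k_i\geq R/(2\kappa(v+1))$. Put $d:=m_0+\cdots+m_{i-1}$ and $t:=4(v+1)$. By \eqref{eq:R} and $q\leq H$,
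\begin{equation}\label{eq:gap}
d\leq\frac{R}{2\kappa q}+1\leq\frac{R}{\kappa q},\qquad m_i\geq\frac{2R}{\kappa tq}-1\geq\frac{R}{\kappa tq}.
\end{equation}

Define $Y_j(z):=\Pi+\alpha^{k_j}z^{m_j}\Pi'$ $(0\leq j\leq v)$ and
\begin{gather*}
{}^t(A,B):=Y_0M(x_1)Y_1\cdots M(x_v)Y_v\,\mathbf{e},\\
C:=Y_0M(x_1)\cdots Y_{i-1}M(x_i),\qquad{}^t(U,V):=C\mathbf{e},
\end{gather*}
where $C$ is the identity matrix if $i=0$. Each $Y_j$ has $q$-size $O(q/Z)$, and each $M(x_j)$ has $q$-size $O(n^\theta)$. By Lemma \ref{lem:size} (i), the polynomials $A,B,U,V$ have $q$-size at most some $w_0\ll(v+1)(q/Z+n^\theta)$. Put $w:=w_0+\log H$. Then $w=o(q)$, so that \eqref{eq:parameters} holds. We check the conditions (I)--(IV).

We have ${}^t(A(1),B(1))=\beta^{-R}M(W)\mathbf{e}$. Let $Q$ be the lower left entry of $M(W)$, that is, the continuant of the word $W$ with its first letter removed. That word contains $\omega^{R-1}$ as a subsequence, and inserting a letter never decreases a continuant. Hence $Q\gg\beta^R$ and $B(1)\geq\beta^{-R}Q\gg1$. The continued fractions of $\gamma$ and of $A(1)/B(1)$ both begin with $W$, so that
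$$|A(1)-\gamma B(1)|\leq2Q^{-2}B(1)\ll e^{w_0}|\alpha|^R.$$
This proves (I). The same argument for the word $\omega^{k_0}x_1\ldots\omega^{k_{i-1}}x_i$ gives $V(1)\gg1$; if this word contains no block $\omega^{k_j}$ with $k_j>0$, then simply $V(1)\geq1$. Moreover $U(1)/V(1)$ lies in $\Q(\beta)$, while $\gamma$ does not. This proves (II).

Since $\det Y_j=\alpha^{k_j}z^{m_j}$, the determinant of $C$ is a constant multiple of $z^d$. The entries of $C$ have degree at most $d$. We have ${}^t(A,B)=CY_i\mathbf{y}$ with $\mathbf{y}\in K[z]^2$, and $\Pi\mathbf{y}$ is proportional to $\mathbf{e}$. Hence
$$AV-BU=\det C\cdot\det(Y_i\mathbf{y},\mathbf{e})=\alpha^{k_i}z^{m_i}\det C\cdot\det(\Pi'\mathbf{y},\mathbf{e})$$
is divisible by $z^{d+m_i}$. With \eqref{eq:gap} this proves (III).

Finally, let $\sigma$ be an automorphism of $\Qbar$ with $\sigma(\beta)=\beta'$. It interchanges $\Pi$ and $\Pi'$ and sends $\alpha$ to $1/\alpha$. Thus
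$$z^{m_j}Y_j^\sigma(1/z)=\alpha^{-k_j}Y_j(z),$$
and ${}^t(U^\dagger,V^\dagger)$ is a constant multiple of $C\mathbf{e}^\sigma$. Therefore $UV^\dagger-VU^\dagger$ is a constant multiple of $\det C$, which proves (IV).

Theorem \ref{thm:criterion} now gives $R\leq t^\kappa H\ll H(\log n)^\kappa$. This contradicts \eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local2}]
The implied constants depend only on $\xi$ and $b$, and $n$ is assumed to be large. Let $\kappa$ be the constant of Theorem \ref{thm:criterion} for $K:=\Q(\xi)$ and $\alpha:=1/b$. Fix an integer $Z\geq\max\{3,2\kappa\log b\}$, and put
$$c_0:=\frac1{2\log Z},\qquad\kappa_0:=\kappa+3,\qquad H:=n(\log n)^2,\qquad R:=n'.$$
Then \eqref{eq:R} holds again. Write $u_k:=x_k-\xi y_k$ and $S_l:=\sum_{k\leq l}u_kb^{-k}$. Since $\xi$ is irrational and $(x_0,y_0)\neq(0,0)$, no $S_l$ vanishes. By assumption, $|S_l|\ll b^{-l}$ for $l\leq R$.

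Let $k_1<\cdots<k_v$ be the indices $k$ with $n<k\leq R$ and $u_k\neq0$, and suppose that $v\leq c_0\log n$. Lemma \ref{lem:Dirichlet} gives $q$ with $\sqrt n\leq q\leq H$ and integers $m_1\leq\cdots\leq m_v$. Put $k_0=m_0:=0$ and $k_{v+1}=m_{v+1}:=\infty$. There is an index $i$ with $0\leq i\leq v$ such that
$$k_i\leq\frac{R}{2\kappa},\qquad k_{i+1}-k_i\geq\frac{R}{2\kappa(v+1)}.$$
With $d:=m_i$ and $t:=4(v+1)$ we obtain, as in \eqref{eq:gap},
\begin{equation}\label{eq:gap2}
d\leq\frac{R}{\kappa q},\qquad m_{i+1}\geq d+\frac{R}{\kappa tq}.
\end{equation}
Define $\gamma:=1/(1-S_n)$, $A=U:=1$, and
$$
B:=1+\sum_{j=1}^vu_{k_j}\alpha^{k_j}z^{m_j},\qquad V:=1+\sum_{j=1}^iu_{k_j}\alpha^{k_j}z^{m_j}.
$$
We have $h(\gamma)\ll n$, so that $h(\gamma)\leq H$. Since $|k_j-\lfloor qm_j\rfloor|\leq q/Z+1$, the four polynomials have $q$-size at most
$$w:=\frac{q\log b}{Z}+\log H.$$
By the choice of $Z$, the inequalities \eqref{eq:parameters} hold.

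With $l:=\max\{n,k_i\}$ we have $B(1)=1+S_R-S_n$ and $V(1)=1+S_l-S_n$. Both numbers exceed $1/2$, and
$$A(1)-\gamma B(1)=-\gamma S_R,\qquad U(1)-\gamma V(1)=-\gamma S_l\neq0.$$
Thus (I) and (II) hold. Since $AV-BU=V-B$ has order at least $m_{i+1}$, condition (III) follows from \eqref{eq:gap2}, and (IV) holds because $U=1$. Theorem \ref{thm:criterion} gives $R\leq t^\kappa H\ll H(\log n)^\kappa$, contrary to \eqref{eq:R}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} B. Adamczewski and Y. Bugeaud, \emph{On the Maillet--Baker continued fractions}, J. Reine Angew. Math. \textbf{606} (2007), 105--121.
\bibitem{BBCP} D. H. Bailey, J. M. Borwein, R. E. Crandall, and C. Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 487--518.
\bibitem{Baker} A. Baker, \emph{Continued fractions of transcendental numbers}, Mathematika \textbf{9} (1962), 1--8.
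\bibitem{BLR} Y. F. Bilu, V. F. Lev, and I. Z. Ruzsa, \emph{Rectification principles in additive number theory}, Discrete Comput. Geom. \textbf{19} (1998), 343--353.
\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem{Bug} Y. Bugeaud, \emph{Automatic continued fractions are transcendental or quadratic}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 1005--1022.
\bibitem{BE} Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. \textbf{133} (2008), 221--250.
\bibitem{BN} Y. Bugeaud and K. D. Nguyen, \emph{Some arithmetical properties of convergents to algebraic numbers}, arXiv:2209.07485.
\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Some new applications of the Subspace Theorem}, Compositio Math. \textbf{131} (2002), 319--340.
\bibitem{KS} N. Kayal and C. Saha, \emph{On the sum of square roots of polynomials and related problems}, ACM Trans. Comput. Theory \textbf{4} (2012), no. 4.
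\bibitem{Kh} A. Ya. Khinchin, \emph{Continued Fractions}, University of Chicago Press, 1964.
\bibitem{Mahler} K. Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.
\bibitem{Mai} E. Maillet, \emph{Introduction \`a la th\'eorie des nombres transcendants et des propri\'et\'es arithm\'etiques des fonctions}, Gauthier-Villars, Paris, 1906.
\bibitem{N} Ku. Nishioka, \emph{Mahler Functions and Transcendence}, Lecture Notes in Math. \textbf{1631}, Springer, 1996.
\bibitem{Osgood} C. F. Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory \textbf{21} (1985), 347--389.
\bibitem{Steinmetz} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. \textbf{368} (1986), 134--141.
\bibitem{Ste} R. Stephan, \emph{The Evertse--Ferretti interval result for a set of weights, and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.
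\bibitem{Stewart} C. L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. \textbf{319} (1980), 63--72.
\bibitem{Wang} J. T.-Y. Wang, \emph{An effective Roth's theorem for function fields}, Rocky Mountain J. Math. \textbf{26} (1996), 1225--1234.
\end{thebibliography}

\end{document}
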